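\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\bary}{bar}
\newcommand{\R}{\mathbb R}
\newcommand{\FF}{\mathcal F}
\newcommand{\UU}{\mathcal U}
\newcommand{\EE}{\mathcal A}
\newcommand{\eps}{\varepsilon}

\title[Amenable actions and topological graphs]{Amenable actions on unital simple $C^*$-algebras from topological graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
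We construct actions of a second countable locally compact group $G$ on topological graphs with compact layers. Using them, we prove that an affine action of $G$ on a metrizable Choquet simplex is amenable if and only if it is the action on traces induced by an amenable action on a unital classifiable $C^*$-algebra. The algebra can be chosen AF exactly when the identity component of $G$ acts trivially on the simplex. It follows that $G$ is exact if and only if it acts amenably on a unital stably finite classifiable $C^*$-algebra, and that every countable exact group acts amenably on a unital simple AF algebra.
\end{abstract}

\maketitle

\section{Introduction}

A nonamenable group may still act amenably on a $C^*$-algebra, and then the crossed product behaves much as if the group were amenable \cite{AD1,BEW,OS}. A second countable locally compact group acts amenably on some unital commutative $C^*$-algebra if and only if it is exact \cite{AD2,BCL,Oz}. Examples on simple $C^*$-algebras came much later \cite{Su0,OS}. They are hardest to find when the algebra is also unital and stably finite, because the group then has to act amenably on the compact simplex of tracial states.

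In \cite{Su1,Su2} Suzuki obtains amenable actions of arbitrary countable groups on stably finite simple $C^*$-algebras without a unit. In the unital case, Gardella, Geffen, Kranz, Naryshkin and Vaccaro \cite{GGKNV} study the weaker condition that the action on traces is amenable; the existence of amenable actions of nonamenable groups was open at that time. Recently Suzuki \cite{Su3} showed that free groups act amenably on unital simple AF algebras. This leaves the problem of deciding which groups act amenably on unital simple stably finite $C^*$-algebras, and which actions on traces can occur.

Here we solve both parts of the problem for second countable locally compact groups $G$. Call a $C^*$-algebra \emph{classifiable} if it is simple, separable, nuclear, $\mathcal Z$-stable and satisfies the UCT. We show that every amenable affine action of $G$ on a metrizable Choquet simplex is induced by an amenable action on a unital classifiable $C^*$-algebra. The algebra may be chosen AF when $G$ is totally disconnected. Consequently exactness is the only restriction on the group. For instance, $SL_3(\mathbb Z)$ acts amenably on a unital simple AF algebra, and $SL_2(\R)$ acts amenably on a unital classifiable $C^*$-algebra whose extreme traces form a circle.

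In \cite{DKQ}, Deaconu, Kumjian and Quigg obtain actions on $C^*$-algebras from actions on topological graphs, and analyze free and proper actions by pulling functions back to a principal bundle and averaging along its fibers. For noncompact $G$, a proper action leaves no nonempty compact set of vertices invariant, so their Morita equivalence theorem does not apply directly to the unital problem. We use graphs whose vertex spaces are compactifications of principal bundles. We also pull functions back to a bundle, but we average against an almost equivariant probability density in place of Haar measure.

The main task is to realize these averages by finitely many edges, in an exactly equivariant way which can be iterated. For this we use a gluing argument and the sampling method of Broder \cite{Br}. To obtain simplicity we adapt an idea of Frisch, Seward and Zucker \cite{FSZ}: pass to tuples of configurations in which, at every position, some coordinate displays a prescribed pattern.

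Section~2 recalls amenability and describes the graphs that we use, together with their $C^*$-algebras. Section~3 introduces the vertex spaces and their gluing property. In Section~4 we approximate an amenable action on a simplex by a principal bundle, and construct one layer of the graph from the preceding layer. Section~5 contains the main theorem and its consequences. Two lemmas on probability measures, needed in Section~4, are proved in the appendix.

\section{Layered topological graphs and their $C^*$-algebras}

Throughout, $G$ is a second countable locally compact group with a fixed left Haar measure and with identity component $G_0$. All actions are continuous. For a compact metrizable space $X$, we write $\Prob(X)$ for the Borel probability measures with the weak$^*$ topology. The tracial state space of a unital $C^*$-algebra $A$ is denoted $T(A)$. An action $\alpha$ on $A$ induces the action $g\varphi=\varphi\circ\alpha_g^{-1}$ on states.

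\begin{definition}\label{amenable}
Let $G$ act on a compact space $X$, let $K\subset G$ be compact and let $\eps>0$. A \emph{$(K,\eps)$-mean} on $X$ is a function $m\ge0$ in $C_c(X\times G)$ such that
\[
\int_G m(x,t)\,dt=1,\qquad \int_G|m(gx,gt)-m(x,t)|\,dt<\eps\qquad(x\in X,\ g\in K).
\]
The action is \emph{amenable} if such means exist for all $K$ and $\eps$.

An action $\alpha$ on a unital $C^*$-algebra $A$ is \emph{amenable} if for all $K$ and $\eps$, and every finite set $S\subset A$, there is $\xi\in C_c(G,A)$ such that, in the Hilbert module $L^2(G,A)$,
\[
\langle\xi,\xi\rangle=1,\qquad \|a\xi-\xi a\|<\eps\quad(a\in S),\qquad\|\tilde\alpha_g\xi-\xi\|<\eps\quad(g\in K).
\]
Here $(\tilde\alpha_g\xi)(t)=\alpha_g(\xi(g^{-1}t))$.
\end{definition}

For the first notion see \cite{AD2}; recall that the stabilizers of an amenable action are amenable groups. The second is the quasi-central approximation property, which by \cite{OS} is equivalent to amenability as defined in \cite{AD1,BEW}. The following observation is known \cite{OS}.

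\begin{lemma}\label{states}
An amenable action on a unital $C^*$-algebra induces an amenable action on the state space, and hence on the tracial state space.
\end{lemma}

\begin{proof}
Given $\xi$ as above, put $m(\varphi,t)=\varphi(\xi(t)^*\xi(t))$. The Cauchy--Schwarz inequality gives $\int|m(g\varphi,gt)-m(\varphi,t)|\,dt\le2\|\tilde\alpha_{g^{-1}}\xi-\xi\|=2\|\tilde\alpha_g\xi-\xi\|$.
\end{proof}

A topological graph $E$ consists of locally compact spaces $E^0$ and $E^1$, a local homeomorphism $s:E^1\to E^0$ and a continuous map $r:E^1\to E^0$. We refer to \cite{Ka} for its Cuntz--Pimsner algebra $C^*(E)$. Actions of $G$ on $E^0$ and $E^1$ which commute with $r$ and $s$ induce an action on $C^*(E)$, by translation of functions \cite[Section~5]{DKQ}.

\begin{definition}
A \emph{tower} is a sequence $X_1,X_2,\dots$ of nonempty compact metrizable $G$-spaces, with continuous equivariant surjections $r_{n,i}:X_{n+1}\to X_n$ for $1\le i\le k_n$. Its \emph{layered graph} $E$ is given by
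\[
E^0=\bigsqcup_nX_n,\qquad E^1=\bigsqcup_nX_{n+1}\times\{1,\dots,k_n\},
\]
with $s(y,i)=y$ and $r(y,i)=r_{n,i}(y)$ for $y\in X_{n+1}$. The group acts on $E$, with $g(y,i)=(gy,i)$. The \emph{algebra of the tower} is the invariant unital corner $A=1_{X_1}C^*(E)1_{X_1}$.
\end{definition}

A tower determines equivariant affine maps
\[
\theta_n:\Prob(X_{n+1})\to\Prob(X_n),\qquad\theta_n(\omega)=\frac1{k_n}\sum_i(r_{n,i})_*\omega.
\]
For $l\le n$ put $\theta_{l,n}=\theta_l\circ\dots\circ\theta_{n-1}$, where $\theta_{n,n}$ is the identity.

\begin{proposition}\label{tower}
Let $A$ be the algebra of a tower.
\begin{enumerate}
\item $A$ is the closure of an increasing union of invariant unital subalgebras $A_n\cong C(X_n)\otimes M_{k_1\cdots k_{n-1}}$. The inclusions are $a\mapsto\operatorname{diag}(a\circ r_{n,i})_i$, and $G$ acts on the first tensor factor only.
\item $T(A)\cong\varprojlim(\Prob(X_n),\theta_n)$, equivariantly.
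\item Suppose that for each $l$ and each nonempty open $O\subset X_l$ there is $n$ such that every vertex in $X_n$ is the source of a path with range in $O$. Then $A$ is simple.
\item If the action on $T(A)$ is amenable, then so is the action on $A$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $t_{n,i}\in C^*(E)$ be the image of the characteristic function of $X_{n+1}\times\{i\}$. It is fixed by $G$. Since $r$ is proper and surjective, all vertices are regular, and the Cuntz--Pimsner relations give
\[
t_{n,i}^*t_{n,j}=\delta_{ij}1_{X_{n+1}},\qquad f=\sum_it_{n,i}(f\circ r_{n,i})t_{n,i}^*\quad(f\in C(X_n)).
\]
For $\mathbf i=(i_1,\dots,i_{n-1})$ put $t_{\mathbf i}=t_{1,i_1}\cdots t_{n-1,i_{n-1}}$. Let $A_n$ be the span of the elements $t_{\mathbf i}ft_{\mathbf j}^*$ with $f\in C(X_n)$. These are the standard spanning elements of $C^*(E)$ which survive compression by $1_{X_1}$. As $C_0(E^0)$ embeds in $C^*(E)$, we obtain (1), and (2) follows.

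For (3), a nonzero closed ideal contains a nonzero element $a$ of some $A_l$. By hypothesis the image of $a$ in some $A_n$ vanishes nowhere on $X_n$, so it generates $A_n$ as an ideal.

For (4), let $m$ be a $(K,\eps)$-mean on $T(A)$. The map $\omega\mapsto m(\omega,\cdot)\in L^1(G)$ is continuous. By (2) and compactness there are an index $l$, a finite partition of unity $(\psi_j)$ on $\Prob(X_l)$, and points $\omega^j\in T(A)$ such that the function
\[
m'(\nu,t)=\sum_j\psi_j(\nu)\,m(\omega^j,t)\qquad(\nu\in\Prob(X_l))
\]
satisfies $\|m'(\omega_l,\cdot)-m(\omega,\cdot)\|_1<\eps$ for all $\omega=(\omega_n)\in T(A)$. The set of those $\nu$ for which
\[
\max_{g\in K}\int_G|m'(g\nu,gt)-m'(\nu,t)|\,dt<3\eps
\]
is open and contains the image of $T(A)$. That image is the intersection of the decreasing compact sets $\theta_{l,n}(\Prob(X_n))$. Hence $m_n(x,t)=m'(\theta_{l,n}(\delta_x),t)$ is a $(K,3\eps)$-mean on $X_n$ for all large $n$.

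Put $\xi_n(t)=m_n(\cdot,t)^{1/2}$, an element of the center of $A_n$. Then $\langle\xi_n,\xi_n\rangle=1$ and $\xi_n$ commutes with $A_n$. Since $|\sqrt a-\sqrt b|^2\le|a-b|$, we also have $\|\tilde\alpha_g\xi_n-\xi_n\|^2\le3\eps$ for $g\in K$. The union of the $A_n$ is dense, so the action is amenable.
\end{proof}

\begin{example}\label{uhf}
If every $X_n$ is a point, then $E$ is a Bratteli diagram and $A$ is a UHF or matrix algebra with the trivial action. If every $X_n$ is totally disconnected, then $A$ is AF.

Given any tower, list each map $r_{n,i}$ exactly $n$ times. This does not change $\theta_n$, and it replaces $A$ by $A\otimes\mathcal Q$, where $G$ acts trivially on the universal UHF algebra $\mathcal Q$. The new algebra is separable, nuclear and $\mathcal Z$-stable, and it satisfies the UCT. It is therefore classifiable as soon as it is simple.
\end{example}

\section{Configurations on a group}

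We first fix some geometry. By \cite{St}, $G$ has a compatible left invariant metric with compact closed balls. If $G$ is not totally disconnected, let $d$ be this metric and put $U=\{1_G\}$. If $G$ is totally disconnected, let $U$ be a compact open subgroup and let $d(g,h)$ be the Hausdorff distance between $gU$ and $hU$. In both cases $d$ is a continuous left invariant pseudometric which is right $U$-invariant in each variable. The balls $B_R=\{g:d(1_G,g)\le R\}$ are compact and symmetric.

Let $\Lambda\subset G$ be a maximal set whose distinct points are at distance greater than $1$. Then $G=\Lambda B_1$. The sets $\lambda B_{1/2}$ are disjoint and have the same positive measure, so $\sup_g|\Lambda\cap gB_R|<\infty$ for every $R$. By greedy coloring, for every $R$ we can color $\Lambda$ with finitely many colors so that distinct points of the same color are at distance greater than $R$.

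A \emph{configuration} over a finite alphabet $\Sigma$ is a Borel map $z:G\to\Sigma$. The group acts on configurations by $(gz)(h)=z(g^{-1}h)$. The space
\[
Q(\Sigma)=\Bigl\{(y_a)_{a\in\Sigma}\in L^\infty(G)^\Sigma:y_a\ge0,\ \sum_ay_a=1\Bigr\}
\]
is compact and metrizable in the weak$^*$ topology, and translation is a continuous action on it. A configuration $z$ gives the point $(1_{z^{-1}(a)})_a$ of $Q(\Sigma)$, which we also denote by $z$. A map of alphabets $\Sigma'\to\Sigma$ induces a continuous equivariant map $Q(\Sigma')\to Q(\Sigma)$. In particular, points over a product alphabet have coordinates.

A continuous function on $Q(\Sigma)$ is \emph{local} if it depends only on the restriction to some ball $B_R$. In that case $f(g^{-1}z)$ depends only on $z|_{gB_R}$. The local functions are dense in $C(Q(\Sigma),\R)$ by the Stone--Weierstrass theorem.

\begin{definition}
A $G$-invariant set $\Omega$ of configurations over $\Sigma$ is \emph{local}, with radius $R\ge1$, if it contains every configuration which agrees on each ball $gB_R$ with some member of $\Omega$.

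A \emph{splice} of $z$ and $z'$ is a configuration which equals $z$ on a right $U$-invariant Borel set and equals $z'$ on its complement. Two members of $\Omega$ are \emph{adjacent} if all their splices lie in $\Omega$. A subset of $\Omega$ is \emph{bounded by $N$} if any two of its members are joined in $\Omega$ by a chain of at most $N$ adjacencies.

A \emph{system} is a pair $(\Omega,Z)$, where $\Omega$ is local and $Z\subset\Omega$ is nonempty, invariant and bounded. Let $Z[N]$ be the set of configurations joined to a member of $Z$ by at most $N$ adjacencies, and let $Z[\infty]=\bigcup_NZ[N]$. The \emph{space} of the system is the closure of $Z[\infty]$ in $Q(\Sigma)$.
\end{definition}

Adjacency is reflexive, symmetric and $G$-invariant. Hence each $Z[N]$ is invariant and bounded, and the space of a system is a compact metrizable $G$-space. We call a system \emph{smooth} if all members of $\Omega$ are right invariant under one open subgroup $U'$. Its space then embeds in $\Sigma^{G/U'}$, so it is totally disconnected.

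\begin{example}\label{product}
Let $U'$ be a subgroup of $U$. The set of all right $U'$-invariant configurations over $\Sigma$ is local, and any two of its members are adjacent.

A finite product of local sets is a local set over the product alphabet. Two tuples are adjacent if and only if they are adjacent in each coordinate.
\end{example}

Adjacency is a version of $\times$-homotopy of graph homomorphisms \cite{Do}, and connectedness conditions of this kind are known to be related to mixing \cite{BBDL}. The important feature of the next lemma is that the glued configuration is again joined to the original ones by a chain of controlled length.

\begin{lemma}\label{glue}
Let $\Omega$ be local with radius $R$, let $Y\subset\Omega$ be bounded by $N\ge1$, and let $z_*\in Y$. Put $L=4RN$. Suppose that $(S_i)$ is a countable family of subsets of $G$ with $d(S_i,S_j)>L$ for $i\ne j$, and let $z_i\in Y$. Then there is $w\in\Omega$ which equals $z_i$ on $S_i$ for all $i$, and which is joined to $z_*$ by at most $N$ adjacencies.
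\end{lemma}

\begin{proof}
Discard the empty sets $S_i$. Choose chains of adjacencies $z_*=z_i^0,z_i^1,\dots,z_i^N=z_i$, and put
\[
\phi_i(g)=\max\bigl\{0,\,N-\lceil d(g,S_i)/2R\rceil\bigr\}.
\]
This function is Borel and right $U$-invariant, and it equals $N$ on $S_i$. On any ball $gB_R$ it takes at most two values, which are consecutive. By the choice of $L$, at most one $\phi_i$ is not identically zero on a given ball $gB_R$. For $0\le n\le N$ define
\[
w^n(g)=\begin{cases}z_i^{\min\{n,\phi_i(g)\}}(g)&\text{if }\phi_i(g)>0,\\ z_*(g)&\text{if }\phi_i(g)=0\text{ for all }i.\end{cases}
\]

Consider a splice of $w^n$ and $w^{n+1}$, and a ball $gB_R$. If all $\phi_i$ vanish on the ball, the splice agrees there with $z_*$. Otherwise just one index $i$ is involved, and $\phi_i$ takes values in some set $\{a,a+1\}$ on the ball, with $0\le a<N$. The superscripts which occur on the ball then belong to $\{b,b+1\}$, where $b=\min\{n,a\}$. So the splice agrees on the ball with a splice of $z_i^b$ and $z_i^{b+1}$, which is a member of $\Omega$.

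By locality every splice of $w^n$ and $w^{n+1}$ lies in $\Omega$. Thus $z_*=w^0,\dots,w^N$ is a chain of adjacencies, and we take $w=w^N$.
\end{proof}

\begin{lemma}\label{spread}
Let $(\Omega,Z)$ be a system with space $X$, and let $f$ be a real local function which is positive somewhere on $X$. Then there are $w_1,\dots,w_p\in Z[\infty]$ such that $\max_if(gw_i)>0$ for every $g\in G$.
\end{lemma}

\begin{proof}
Suppose that $f$ depends only on $B_R$. Choose $N$ and $z\in Z[N]$ with $f(z)>0$. Choose a compact neighborhood $V$ of $1_G$ such that $f(v^{-1}z)>0$ for $v\in V$, and a finite set $H$ with $B_1\subset HV$. Then $G=\Lambda HV$. Put $K=HVB_R$, and let $L$ be the constant of Lemma~\ref{glue} for $Y=Z[N]$.

Color $\Lambda$ with finitely many colors so that the sets $\lambda K$ of any one color are at distance greater than $L$ from each other. For each color $c$ and each $h\in H$, Lemma~\ref{glue} gives $w_{c,h}\in Z[\infty]$ which equals $\lambda hz$ on $\lambda K$ for all $\lambda$ of color $c$. If $g=\lambda hv$ with $\lambda$ of color $c$, then $gB_R\subset\lambda K$. Hence $f(g^{-1}w_{c,h})=f(v^{-1}z)>0$.
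\end{proof}

Imposing a new constraint on a local set may destroy boundedness. The following lemma shows that boundedness survives if we take several copies and allow one exception at each position.

\begin{lemma}\label{repeat}
Let $(\Omega,Z)$ be a system over $\Sigma$ with space $X$. Let $P\subset Q(\Sigma)$ be a set which contains $Z$ and is defined by finitely many inequalities $f\ge0$ with $f$ local. For $M\ge1$ put
\begin{align*}
\Omega'&=\{(w_1,\dots,w_M)\in\Omega^M:\text{for each $g\in G$, at most one $gw_j$ is not in $P$}\},\\
Z'&=\{(z,\dots,z):z\in Z\}.
\end{align*}
Then $(\Omega',Z')$ is a system. Each coordinate map sends its space $X'$ onto $X$, and every point of $X'$ has at most one coordinate outside $P$.
\end{lemma}

\begin{proof}
The set $\Omega'$ is invariant. It is local because the condition imposed at each $g$ involves only a ball of fixed radius. Since $Z$ is invariant and contained in $P$, the set $\Omega'$ contains every tuple with one entry in $\Omega$ and all other entries in $Z$. So if all entries but one belong to $Z$, moving the remaining entry along a chain in $\Omega$ produces a chain in $\Omega'$.

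We can therefore change $(z,\dots,z)$ into $(z',\dots,z')$ one entry at a time. If $Z$ is bounded by $N$, this shows that $Z'$ is bounded by $MN$. The coordinate maps preserve adjacency, so they send $Z'[\infty]$ into $Z[\infty]$. Moving a single entry shows that they send it onto $Z[\infty]$. The last two assertions now follow by taking closures, since $X'$ is compact and $P$ is closed.
\end{proof}

\section{Amenable actions on simplices}

In this section $G$ acts amenably, by affine homeomorphisms, on a nonempty metrizable Choquet simplex $\Delta$. We regard $\Delta$ as a norm compact convex subset of real $\ell^2$. We write $\bary:\Prob(\Delta)\to\Delta$ for the barycenter map, and $\Aff(\Delta)$ for the real continuous affine functions.

For a finite set $J\subset\Delta$, consider the trivial principal bundle $G\times J\to J$ and the equivariant map $(t,\sigma)\mapsto t\sigma$ from $G\times J$ to $\Delta$. Our first result makes $\Delta$ an approximate equivariant retract of the probability measures on such a bundle. The norm of a measure is its total variation.

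\begin{proposition}\label{bundle}
Let $K\subset G$ be compact and let $\delta>0$. There are a finite set $J\subset\Delta$, a compact set $C\subset G$, and a norm continuous affine map $\tau\mapsto\mu_\tau$ from $\Delta$ to the probability measures on $G\times J$ supported in $C\times J$, such that
\[
\|\mu_{g\tau}-g\mu_\tau\|\le\delta\quad\text{and}\quad\Bigl\|\int t\sigma\,d\mu_\tau(t,\sigma)-\tau\Bigr\|\le\delta\qquad(g\in K,\ \tau\in\Delta).
\]
\end{proposition}

\begin{proof}
Let $m$ be a $(K,\delta/2)$-mean supported in $\Delta\times C$, with $C$ compact. Since $C$ acts equicontinuously, there is a partition of unity $(\psi_\sigma)_{\sigma\in J}$ on $\Delta$, indexed by a finite set $J\subset\Delta$, such that $\|t\rho-t\sigma\|\le\delta/2$ whenever $t\in C$ and $\psi_\sigma(\rho)\ne0$. Let $\nu_\rho$ be the probability measure on $G\times J$ with density $m(\rho,t)\psi_\sigma(t^{-1}\rho)$. Then $\rho\mapsto\nu_\rho$ is norm continuous, and it satisfies both required inequalities with $\delta/2$ in place of $\delta$. It remains to make this map affine.

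Let $\beta_\tau$ and $\beta^n_\tau$ be as in Lemma~\ref{selection}. By uniqueness of boundary measures, $\beta_{g\tau}=g\beta_\tau$. The map $\beta\mapsto\int\nu_\rho\,d\beta(\rho)$ on $\Prob(\Delta)$ is continuous from the weak$^*$ topology to the norm topology. Hence the functions
\[
e_n(g,\tau)=\Bigl\|\int\nu_\rho\,d(\beta^n_{g\tau}-g\beta^n_\tau)(\rho)\Bigr\|
\]
are continuous on $K\times\Delta$, are bounded by $2$, and tend to $0$ pointwise. They therefore tend to $0$ weakly in $C(K\times\Delta)$. By Mazur's theorem there is a finite convex combination with $\sum_nc_ne_n\le\delta/2$ which uses only indices $n\ge2/\delta$. Put
\[
\mu_\tau=\sum_nc_n\int\nu_\rho\,d\beta^n_\tau(\rho).
\]
For $g\in K$ we have
\[
\|\mu_{g\tau}-g\mu_\tau\|\le\sum_nc_ne_n(g,\tau)+\sup_\rho\|\nu_{g\rho}-g\nu_\rho\|\le\delta.
\]
Finally, $\int t\sigma\,d\mu_\tau$ is within $\delta/2$ of $\sum_nc_n\bary(\beta^n_\tau)$, which is within $\delta/2$ of $\tau$.
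\end{proof}

\begin{definition}
Let $\eta>0$. An \emph{$\eta$-model} consists of a system $(\Omega,Z)$ with space $X$, a continuous map $\pi:X\to\Delta$, and configurations $z_\tau\in Z$ for $\tau\in\Delta$, such that
\[
\|\pi(gz_\tau)-g\tau\|\le\eta\qquad(g\in G,\ \tau\in\Delta).
\]
We extend $\pi$ to $\Prob(X)$ by $\pi(\omega)=\bary(\pi_*\omega)$.
\end{definition}

No continuity or measurability of $\tau\mapsto z_\tau$ is required.

\begin{example}\label{label}
For each $\eta>0$ there is an $\eta$-model which simply records approximate orbits. Choose a compact symmetric neighborhood $V$ of $1_G$ which moves each point of $\Delta$ by at most $\eta/3$. Let $U'\subset U\cap V$ be a compact open subgroup if $G$ is totally disconnected, and the trivial subgroup otherwise. Take as alphabet a finite ordered $\eta/3$-dense set $\Sigma_0\subset\Delta$. Let $\Omega_0=Z_0$ be the set of all right $U'$-invariant configurations.

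Fix a representative $\bar g$ of each coset $gU'$, and let $\ell_\tau(g)$ be the first point of $\Sigma_0$ within $\eta/3$ of $\bar g^{-1}\tau$. Then $\ell_\tau\in\Omega_0$ and $\|\ell_\tau(g)-g^{-1}\tau\|\le2\eta/3$. Define a local map $\pi_0:Q(\Sigma_0)\to\Delta$ by
\[
\pi_0(y)=\frac1{|V|}\int_V\sum_{\sigma\in\Sigma_0}y_\sigma(v)\,\sigma\,dv,
\]
where $|V|$ is the Haar measure of $V$. The point $\pi_0(g^{-1}\ell_\tau)$ is an average of the points $\ell_\tau(gv)$ with $v\in V$, so it is within $\eta$ of $g^{-1}\tau$. This model is smooth when $G$ is totally disconnected.
\end{example}

Given a model, we pull a function on $X$ back to the bundle $G\times J$ and integrate it against $\mu_\tau$. The next result replaces this integral by a finite average, with an error which is uniform over the whole group.

\begin{proposition}\label{sample}
Consider an $\eta$-model as above, a finite set $\FF$ of local functions with values in $[-1,1]$, and $\eps>0$. There are a continuous affine map $\kappa:\Delta\to\Prob(X)$, integers $k$ and $N$, and configurations $w_{\tau,1},\dots,w_{\tau,k}\in Z[N]$ for each $\tau\in\Delta$, such that $\|\pi(\kappa(\tau))-\tau\|\le2\eta$ and
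\begin{equation}\label{average}
\Bigl|\frac1k\sum_{l=1}^kf(gw_{\tau,l})-\kappa(g\tau)(f)\Bigr|\le\eps\qquad(g\in G,\ \tau\in\Delta,\ f\in\FF).
\end{equation}
\end{proposition}

\begin{proof}
Suppose that the members of $\FF$ depend only on $B_R$ and that $Z$ is bounded by $N\ge1$. Let $L$ be the constant of Lemma~\ref{glue} for $Y=Z$, and put
\[
D=L+2R+3,\qquad b=\sup_g|\Lambda\cap gB_D|,\qquad\delta=\min\Bigl\{\eta,\frac{\eps}{6b+3}\Bigr\}.
\]
Apply Proposition~\ref{bundle} to $K=B_D$ and $\delta$, and define
\[
\kappa(\tau)(f)=\int_{G\times J}f(tz_\sigma)\,d\mu_\tau(t,\sigma)\qquad(f\in C(X)).
\]
Then $\kappa$ is continuous and affine, and $\|\pi(\kappa(\tau))-\tau\|\le\eta+\delta\le2\eta$.

We next discretize the bundle. Choose a symmetric open neighborhood $V$ of $1_G$ such that
\begin{equation}\label{uniform}
|f(tvy)-f(ty)|\le\delta\qquad(t\in B_1C,\ v\in V,\ y\in X,\ f\in\FF),
\end{equation}
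and a finite set $H$ with $B_1\subset HV$. Put $I=\Lambda\times H\times J$. For $i=(\lambda,h,\sigma)\in I$ put $z^i=\lambda hz_\sigma\in Z$. The countably many sets $\lambda B_1\cap\lambda hV$ cover $G$. So there is a Borel map $q:G\times J\to I$ of the form $q(t,\sigma)=(\lambda,h,\sigma)$, where $t\in\lambda B_1\cap\lambda hV$.

For $u\in\Lambda$, let $I_u\subset I$ consist of the triples whose first entry lies in $uB_DCB_1$. These sets of first entries have uniformly bounded diameter. By coloring $\Lambda$ we obtain a finite set $\Gamma$ and a map $\chi:I\to\Gamma$ which is injective on every $I_u$. Let $c_1,\dots,c_k:\Prob(\Gamma)\to\Gamma$ be the maps given by Lemma~\ref{minhash} for $\Gamma$ and $\delta$. None of these choices depends on a point of $\Delta$.

Now fix $\tau\in\Delta$. The measure $\mu^g=g\mu_{g^{-1}\tau}$ is supported in $gC\times J$. We have $\|\mu^g-\mu^{g'}\|\le\delta$ whenever $d(g,g')\le D$, and
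\[
\kappa(g^{-1}\tau)(f)=\int f(g^{-1}tz_\sigma)\,d\mu^g(t,\sigma).
\]
For $u\in\Lambda$ let $p_u=q_*\mu^u$. If $d(g,u)\le1$, we replace $\mu^g$ by $\mu^u$ in the last integral and then use \eqref{uniform}, noting that $g^{-1}t\in B_1C$ for $t\in uC$. This gives
\begin{equation}\label{discrete}
\Bigl|\kappa(g^{-1}\tau)(f)-\sum_{i\in I}p_u(i)f(g^{-1}z^i)\Bigr|\le2\delta\qquad(f\in\FF).
\end{equation}

If $u,u'\in\Lambda$ and $d(u,u')\le D$, then $p_u$ and $p_{u'}$ are both supported in $I_u$, and $\|p_u-p_{u'}\|\le\delta$. Let $i_l(u)$ be the unique point of $\supp p_u$ whose image under $\chi$ is $c_l(\chi_*p_u)$. By Lemma~\ref{minhash},
\begin{equation}\label{law}
\Bigl\|\frac1k\sum_l\delta_{i_l(u)}-p_u\Bigr\|\le\delta.
\end{equation}
The same lemma shows that, when $d(u,u')\le D$, we have $i_l(u)\ne i_l(u')$ for at most $3\delta k$ values of $l$. Say that $u$ is \emph{$l$-stable} if $i_l(u')=i_l(u)$ for all $u'\in\Lambda\cap uB_D$. Each $u$ is $l$-stable for all but at most $3b\delta k$ values of $l$.

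For fixed $l$, let $S_i$ be the union of the balls $uB_{R+1}$ over the $l$-stable points $u$ with $i_l(u)=i$. Two $l$-stable points with different values of $i_l$ are at distance greater than $D$. Hence $d(S_i,S_j)\ge D-2(R+1)>L$ for $i\ne j$. By Lemma~\ref{glue} there is $w_{\tau,l}\in Z[N]$ which equals $z^i$ on $S_i$ for every $i$.

Given $g\in G$, choose $u\in\Lambda$ with $d(g,u)\le1$. Then $gB_R\subset uB_{R+1}$, so $f(g^{-1}w_{\tau,l})=f(g^{-1}z^{i_l(u)})$ whenever $u$ is $l$-stable. Together with \eqref{law} and \eqref{discrete}, this yields
\[
\Bigl|\frac1k\sum_lf(g^{-1}w_{\tau,l})-\kappa(g^{-1}\tau)(f)\Bigr|\le6b\delta+\delta+2\delta\le\eps.\qedhere
\]
\end{proof}

We can now construct one layer of the graph. The order of the quantifiers matters: the accuracy of the new model may be chosen after $\kappa$ is known.

\begin{theorem}\label{layer}
Consider an $\eta$-model with space $X$ and map $\pi$. Let $\FF\subset C(X,[-1,1])$ be finite, let $\UU$ be a finite family of nonempty open subsets of $X$, and let $\eps>0$. Then there is a continuous affine map $\kappa:\Delta\to\Prob(X)$ which satisfies $\|\pi(\kappa(\tau))-\tau\|\le2\eta$ for all $\tau$ and has the following property.

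For every sufficiently small $\eta'>0$ there are an $\eta'$-model, with space $X'$ and map $\pi'$, and continuous equivariant surjections $r_1,\dots,r_n:X'\to X$, such that for all $y\in X'$:
\begin{enumerate}
\item $\bigl|\frac1n\sum_if(r_i(y))-\kappa(\pi'(y))(f)\bigr|\le\eps$ for every $f\in\FF$;
\item every $O\in\UU$ contains some $r_i(y)$.
\end{enumerate}
If $G$ is totally disconnected and the given model is smooth, then the new model is smooth.
\end{theorem}

\begin{proof}
Let $(\Omega,Z)$ be the given system. After approximating and decreasing $\eps$, we may assume that $\FF$ consists of local functions with values in $[-1,1]$. For each $O\in\UU$ choose a local function $f_O$ which is positive at some point of $O$ and strictly negative on $X\setminus O$.

Apply Proposition~\ref{sample} with $\eps/4$ in place of $\eps$. This provides $\kappa$ and, for each $\tau$, a list of configurations. Repeat each list a large fixed number of times, and append the finitely many configurations which Lemma~\ref{spread} gives for the functions $f_O$. After changing $k$ and $N$, we have lists $w_{\tau,1},\dots,w_{\tau,k}\in Z[N]$ which satisfy \eqref{average} with error $\eps/2$, and which also satisfy
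\[
\max_lf_O(gw_{\tau,l})>0\qquad(g\in G,\ \tau\in\Delta,\ O\in\UU).
\]

Let $\eta'$ be so small that $|\kappa(\tau)(f)-\kappa(\tau')(f)|\le\eps/4$ whenever $f\in\FF$ and $\|\tau-\tau'\|\le\eta'$. Let $\Omega_0$, $\pi_0$ and $\ell_\tau$ form the $\eta'$-model of Example~\ref{label}. Put
\[
\Omega_1=\Omega^k\times\Omega_0,\qquad b_\tau=(w_{\tau,1},\dots,w_{\tau,k},\ell_\tau),\qquad Z_1=\{gb_\tau:g\in G,\ \tau\in\Delta\}.
\]
Since $Z_1\subset Z[N]^k\times\Omega_0$, Example~\ref{product} shows that $(\Omega_1,Z_1)$ is a system with $Z_1[\infty]=Z[\infty]^k\times\Omega_0$. In particular, each of the first $k$ coordinate maps sends its space onto $X$.

Let $P$ be the set of points over the alphabet of $\Omega_1$ whose coordinates $x_1,\dots,x_k,\ell$ satisfy
\[
\Bigl|\frac1k\sum_lf(x_l)-\kappa(\pi_0(\ell))(f)\Bigr|\le\frac{3\eps}4\quad(f\in\FF),\qquad\max_lf_O(x_l)\ge0\quad(O\in\UU).
\]
This set is defined by finitely many local inequalities, and it contains $Z_1$ by our choices. Apply Lemma~\ref{repeat} to $(\Omega_1,Z_1)$ and $P$, with $M\ge\max\{2,8/\eps\}$. Let $X'$ be the space of the resulting system.

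A point $y\in X'$ has $M$ blocks of coordinates $(x^j_1,\dots,x^j_k,\ell^j)$. Define
\[
\pi'(y)=\frac1M\sum_j\pi_0(\ell^j),\qquad z'_\tau=(b_\tau,\dots,b_\tau).
\]
Then $\pi'(gz'_\tau)=\pi_0(g\ell_\tau)$, so we have an $\eta'$-model. It is smooth under the stated hypotheses. Let $r_1,\dots,r_n$ be the $kM$ surjections $y\mapsto x^j_l$.

At most one block of $y$ lies outside $P$. Since $\kappa$ is affine, averaging over the blocks bounds the expression in (1) by $3\eps/4+2/M\le\eps$. At least one block lies in $P$, and this gives (2).
\end{proof}

\section{Amenable actions on simple $C^*$-algebras}

\begin{theorem}\label{main}
Let a second countable locally compact group $G$ act by affine homeomorphisms on a nonempty metrizable Choquet simplex $\Delta$. The following are equivalent:
\begin{enumerate}
\item[(a)] the action on $\Delta$ is amenable;
\item[(b)] there are an amenable action of $G$ on a unital classifiable $C^*$-algebra $A$ and an equivariant affine homeomorphism $T(A)\cong\Delta$.
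\end{enumerate}
When these conditions hold, $A$ may be taken to be the algebra of a tower. It may be taken to be AF if and only if $G_0$ acts trivially on $\Delta$.
\end{theorem}

\begin{proof}
Lemma~\ref{states} shows that (b) implies (a). Assume (a). We identify the traces by an approximate intertwining, as is done without a group in \cite{Th}. There are four steps:
\begin{enumerate}
\item build a tower whose algebra $A$ is classifiable;
\item define a continuous affine injection $\Pi:T(A)\to\Delta$;
\item prove that $\Pi$ is surjective and equivariant;
\item treat the AF case.
\end{enumerate}

\begin{step}
Fix a dense sequence $(a_n)$ in the unit ball of $\Aff(\Delta)$. We recursively construct $\eta_n$-models with spaces $X_n$ and maps $\pi_n$, finite subsets $\EE_n$ of this unit ball, and the maps of a tower. When $X_n$ has been constructed, we fix a dense sequence $(f_{n,j})_j$ in $C(X_n,[-1,1])$ and a base $(O_{n,j})_j$ of nonempty open subsets of $X_n$.

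Start with the smooth system over a one-letter alphabet. Let $\pi_1$ be constant, let $\eta_1$ exceed the diameter of $\Delta$, and let $\EE_1=\emptyset$.

At stage $n$, let $\FF_n$ consist of the functions $a\circ\pi_n$ for $a\in\EE_n$, and the functions $x\mapsto\theta_{l,n}(\delta_x)(f_{l,j})$ for $l,j\le n$. For $l,j\le n$, the vertices in $X_n$ which are sources of paths with range in $O_{l,j}$ form an open set. It is nonempty because the maps of the tower are surjective. Let $\UU_n$ be the family of these sets.

Theorem~\ref{layer}, applied to $\FF_n$, $\UU_n$ and $\eps=2^{-n}$, gives a map $\kappa_n$. Put
\[
\EE_{n+1}=\EE_n\cup\{a_n\}\cup\{\tau\mapsto\kappa_n(\tau)(f):f\in\FF_n\}.
\]
Choose $\eta_{n+1}\le2^{-n}$ small enough for that theorem, and such that each $a\in\EE_{n+1}$ varies by at most $2^{-n-1}$ between points at distance at most $2\eta_{n+1}$. The theorem now provides the next model and the maps $r_{n,i}$. We list each of these maps $n$ times.

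For $\tau\in\Delta$ and $\omega\in\Prob(X_{n+1})$ we have
\begin{align}
|a(\pi_n(\kappa_n(\tau)))-a(\tau)|&\le2^{-n}\qquad(a\in\EE_n),\label{first}\\
|\theta_n(\omega)(f)-\kappa_n(\pi_{n+1}(\omega))(f)|&\le2^{-n}\qquad(f\in\FF_n).\label{second}
\end{align}
The first estimate holds by the choice of $\eta_n$. The second follows by integrating Theorem~\ref{layer}(1) against $\omega$, since $\kappa_n$ is continuous and affine.

Let $A$ be the algebra of this tower. By Theorem~\ref{layer}(2), each vertex in $X_{n+1}$ is the source of a path with range in $O_{l,j}$ whenever $l,j\le n$. Thus $A$ is simple by Proposition~\ref{tower}(3), and it is classifiable by Example~\ref{uhf}.
\end{step}

\begin{step}
For $a\in\EE_n$, apply \eqref{second} to $f=a\circ\pi_n$ and then use \eqref{first}. We obtain
\[
|a(\pi_n(\theta_n(\omega)))-a(\pi_{n+1}(\omega))|\le2^{1-n}\qquad(\omega\in\Prob(X_{n+1})).
\]
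Summing these inequalities gives
\begin{equation}\label{telescope}
|a(\pi_l(\theta_{l,n}(\omega)))-a(\pi_n(\omega))|\le2^{2-l}\qquad(l\le n,\ a\in\EE_l,\ \omega\in\Prob(X_n)).
\end{equation}
Identify $T(A)$ with $\varprojlim\Prob(X_n)$. The union of the sets $\EE_l$ separates the points of the compact space $\Delta$. Hence \eqref{telescope} shows that
\[
\Pi(\omega)=\lim_n\pi_n(\omega_n)
\]
exists uniformly in $\omega=(\omega_n)\in T(A)$. The map $\Pi$ is continuous and affine, and $|a(\Pi(\omega))-a(\pi_l(\omega_l))|\le2^{2-l}$ for $a\in\EE_l$.

If $f\in\FF_n$, then $\tau\mapsto\kappa_n(\tau)(f)$ belongs to $\EE_{n+1}$. The last estimate and \eqref{second} give
\[
|\omega_n(f)-\kappa_n(\Pi(\omega))(f)|\le3\cdot2^{-n}.
\]
Suppose that $\Pi(\omega)=\Pi(\omega')$. By the definition of $\FF_n$ it follows that
\[
|\omega_l(f_{l,j})-\omega'_l(f_{l,j})|\le6\cdot2^{-n}\qquad(n\ge l,j).
\]
Letting $n\to\infty$ shows that $\omega=\omega'$. So $\Pi$ is injective.
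\end{step}

\begin{step}
Fix $\tau\in\Delta$, and let $x_n\in X_n$ be the configuration $z_\tau$ of the $n$th model. Pass to a subsequence of the indices $n$ along which $\theta_{l,n}(\delta_{x_n})$ converges for every $l$. The limits $\omega_l$ define a point $\omega\in T(A)$.

Let $g\in G$. By equivariance, $\theta_{l,n}(\delta_{gx_n})\to g\omega_l$ along the same subsequence. Also $\pi_n(gx_n)\to g\tau$, because $\eta_n\to0$. Hence \eqref{telescope} gives
\[
|a(\pi_l(g\omega_l))-a(g\tau)|\le2^{2-l}\qquad(a\in\EE_l).
\]
Letting $l\to\infty$, we conclude that $\Pi(g\omega)=g\tau$ for all $g\in G$.

In particular $\Pi$ is surjective, so it is an affine homeomorphism. The identity just proved says that $\Pi^{-1}(g\tau)=g\Pi^{-1}(\tau)$. Thus $\Pi$ is equivariant, and the action on $T(A)$ is amenable. By Proposition~\ref{tower}(4) the action on $A$ is amenable, which proves (b).
\end{step}

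\begin{step}
Suppose that $G_0$ acts trivially on $\Delta$. Integrating means over the cosets of $G_0$ shows that the action of the totally disconnected group $G/G_0$ on $\Delta$ is amenable. Carry out Steps 1--3 for this group. All the models are smooth, so all $X_n$ are totally disconnected and $A$ is AF. Now regard the tower as a tower of $G$-spaces. The action of $G$ on $T(A)\cong\Delta$ is amenable, so the action of $G$ on $A$ is amenable by Proposition~\ref{tower}(4).

Conversely, let $\alpha$ be an action of $G$ on a unital AF algebra. Close projections are unitarily equivalent. Hence, for each projection $p$ and trace $\tau$, the function $g\mapsto\tau(\alpha_g(p))$ is locally constant, and so it is constant on $G_0$. The projections span a dense subspace, so $G_0$ fixes every trace.\qedhere
\end{step}
\end{proof}

\begin{corollary}\label{exact}
Let $G$ be a second countable locally compact group.
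\begin{enumerate}
\item $G$ acts amenably on a unital stably finite classifiable $C^*$-algebra if and only if $G$ is exact.
\item $G$ acts amenably on a unital simple AF algebra if and only if $G$ is exact and $G_0$ is amenable.
\end{enumerate}
In particular, every countable exact group acts amenably on a unital simple AF algebra.
\end{corollary}

\begin{proof}
By \cite{AD2,BCL}, $G$ is exact if and only if it acts amenably on a nonempty compact Hausdorff space $Y$. So exactness is necessary in both parts, by Lemma~\ref{states}. In (2), $G_0$ fixes a trace by Step~4. It is then a closed subgroup of a stabilizer of an amenable action, and hence amenable.

Suppose that $G$ is exact. A sequence of means generates a separable invariant subalgebra of $C(Y)$, so we may take $Y$ metrizable. Integrating the means in the first variable shows that the action on $\Prob(Y)$ is amenable. Apply Theorem~\ref{main} with $\Delta=\Prob(Y)$. The resulting algebra is simple and has a tracial state, so it is stably finite.

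If $G_0$ is also amenable, the $G_0$-fixed points of $\Prob(Y)$ form a nonempty compact invariant set $Y'$. The action of $G$ on $Y'$ is amenable, and we apply the theorem with $\Delta=\Prob(Y')$.
\end{proof}

\begin{corollary}
Every countable nonamenable exact group $G$ acts on a unital simple AF algebra $B$ in such a way that $B\rtimes_rG$ is a Kirchberg algebra.
\end{corollary}

\begin{proof}
Let $A$ be the AF algebra constructed in Corollary~\ref{exact}. Put $B=A\otimes\bigotimes_GM_2$, with the Bernoulli shift on the second factor. This action is amenable, so $B\rtimes_rG$ is nuclear \cite{AD1}. Every $g\ne1_G$ moves a central sequence of the second factor by a fixed positive distance, so it acts by an outer automorphism. Hence $B\rtimes_rG$ is simple \cite{Ki}.

By Example~\ref{uhf}, $B\rtimes_rG$ has $\mathcal Q$ as a tensor factor. It has no tracial state, because an amenable action of a nonamenable group on $T(B)$ has no fixed point. A unital simple nuclear $\mathcal Z$-stable $C^*$-algebra without tracial states is purely infinite (see \cite[Section~1]{STW}).
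\end{proof}

\begin{example}
A nonelementary hyperbolic group $G$ acts amenably on its boundary \cite{Ad}. It therefore acts amenably on a unital simple AF algebra whose extreme traces form the $G$-space $\partial G$.

The group $SL_2(\R)$ acts amenably on the projective line, which is its quotient by a closed amenable subgroup. So it acts amenably on a unital classifiable $C^*$-algebra whose extreme traces form the projective line. By Corollary~\ref{exact}, it has no amenable action on a unital simple AF algebra.

If $G$ is amenable, then Theorem~\ref{main} applies to every affine action of $G$ on a metrizable Choquet simplex.
\end{example}

\begin{remark}
The sets $Z[\infty]$ of the successive models, with their coordinate maps, form a discrete graph $F$. The group acts freely and properly on the skew product $F\times G$ for the trivial cocycle, as in \cite{DKQ}. The map $(z,g)\mapsto gz$ gives an equivariant graph morphism from $F\times G$ to our layered graph, with dense range. In this sense our graph is a compactification of a principal bundle.

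The construction prescribes the traces but not the $K$-theory. In particular, we do not determine which individual classifiable $C^*$-algebras admit an amenable action of a given group.
\end{remark}

\appendix

\section{Selection and sampling of probability measures}

Let $\Delta\subset\ell^2$ be a metrizable Choquet simplex. Each $\tau\in\Delta$ is the barycenter of a unique probability measure $\beta_\tau$ concentrated on the extreme points. For a continuous convex function $q$ on $\Delta$, the upper envelope
\[
\hat q(\tau)=\inf\{a(\tau):a\in\Aff(\Delta),\ a\ge q\}
\]
is upper semicontinuous and affine, and $\hat q(\tau)=\beta_\tau(q)$; see \cite[Chapter~II]{Al}.

We also use the selection theorem of Lazar \cite{La}. It states that a lower semicontinuous set-valued map from a Choquet simplex to a Fr\'echet space, with nonempty closed values and convex graph, has a continuous affine selection. The following approximation is essentially known \cite{LMNSS}, and we include a proof.

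\begin{lemma}\label{selection}
There are continuous affine maps $\tau\mapsto\beta^n_\tau$ from $\Delta$ to $\Prob(\Delta)$ such that $\|\bary(\beta^n_\tau)-\tau\|\le1/n$ and $\beta^n_\tau\to\beta_\tau$ for every $\tau\in\Delta$.
\end{lemma}

\begin{proof}
Let $q(\tau)=\|\tau\|^2$, a strictly convex function. The set
\[
\{(\tau,\beta)\in\Delta\times\Prob(\Delta):\|\bary(\beta)-\tau\|<1/n,\ \hat q(\tau)-\beta(q)<1/n\}
\]
is convex and relatively open, and it contains every pair $(\tau,\beta_\tau)$. Embed $\Prob(\Delta)$ affinely in $\ell^2$, and apply Lazar's theorem to the closures of the fibers over $\Delta$. We obtain a continuous affine map $\beta^n$ which satisfies the two inequalities with $\le$ in place of $<$.

Let $\beta$ be a cluster point of $(\beta^n_\tau)_n$. Then $\bary(\beta)=\tau$ and $\beta(q)\ge\hat q(\tau)$. By the definition of the envelope, $\hat q(\tau)\ge\beta(\hat q)$. But $\hat q\ge q$, with strict inequality at every point which is not extreme. Therefore $\beta$ is concentrated on the extreme points, and $\beta=\beta_\tau$.
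\end{proof}

The last lemma is a form of the min-wise sampling method of \cite{Br}.

\begin{lemma}\label{minhash}
Let $\Gamma$ be a nonempty finite set and let $\delta>0$. There are maps $c_1,\dots,c_k:\Prob(\Gamma)\to\Gamma$ such that, for all $p,p'\in\Prob(\Gamma)$, we have $c_l(p)\in\supp p$ for every $l$, and
\[
\Bigl\|\frac1k\sum_l\delta_{c_l(p)}-p\Bigr\|\le\delta,\qquad\frac1k\,\bigl|\{l:c_l(p)\ne c_l(p')\}\bigr|\le\|p-p'\|+2\delta.
\]
\end{lemma}

\begin{proof}
Fix an integer $M\ge|\Gamma|/\delta$. For each $p$, round the numbers $Mp(\gamma)$ up or down to integers $n_p(\gamma)$ with sum $M$. Then $\|n_p/M-p\|\le\delta$, and $n_p$ vanishes off $\supp p$. Put
\[
S(p)=\{(\gamma,j):1\le j\le n_p(\gamma)\}\subset\Gamma\times\{1,\dots,M\}.
\]
Let $l$ run over all linear orders of $\Gamma\times\{1,\dots,M\}$, and let $c_l(p)$ be the first coordinate of the least element of $S(p)$.

The least element is uniformly distributed on $S(p)$, so $c_l(p)$ has distribution $n_p/M$. If $c_l(p)\ne c_l(p')$, then the least element of $S(p)\cup S(p')$ lies in the symmetric difference of the two sets. The proportion of orders for which this happens is
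\[
\frac{|S(p)\mathbin{\triangle}S(p')|}{|S(p)\cup S(p')|}\le\frac{\|n_p-n_{p'}\|}{M}\le\|p-p'\|+2\delta.\qedhere
\]
\end{proof}

\begin{thebibliography}{GGKNV}

\bibitem[Ad]{Ad} S. Adams, \emph{Boundary amenability for word hyperbolic groups and an application to smooth dynamics of simple groups}, Topology \textbf{33} (1994).

\bibitem[Al]{Al} E. M. Alfsen, \emph{Compact convex sets and boundary integrals}, Springer, 1971.

\bibitem[AD1]{AD1} C. Anantharaman-Delaroche, \emph{Syst\`emes dynamiques non commutatifs et moyennabilit\'e}, Math. Ann. \textbf{279} (1987).

\bibitem[AD2]{AD2} C. Anantharaman-Delaroche, \emph{Amenability and exactness for dynamical systems and their $C^*$-algebras}, Trans. Amer. Math. Soc. \textbf{354} (2002).

\bibitem[BBDL]{BBDL} R. Brice\~no, A. Bulatov, V. Dalmau and B. Larose, \emph{Dismantlability, connectedness, and mixing in relational structures}, J. Combin. Theory Ser. B \textbf{147} (2021).

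\bibitem[Br]{Br} A. Z. Broder, \emph{On the resemblance and containment of documents}, Compression and Complexity of Sequences, IEEE, 1997.

\bibitem[BCL]{BCL} J. Brodzki, C. Cave and K. Li, \emph{Exactness of locally compact groups}, Adv. Math. \textbf{312} (2017).

\bibitem[BEW]{BEW} A. Buss, S. Echterhoff and R. Willett, \emph{Amenability and weak containment for actions of locally compact groups on $C^*$-algebras}, Mem. Amer. Math. Soc. \textbf{301} (2024).

\bibitem[DKQ]{DKQ} V. Deaconu, A. Kumjian and J. Quigg, \emph{Group actions on topological graphs}, Ergodic Theory Dynam. Systems \textbf{32} (2012).

\bibitem[Do]{Do} A. Dochtermann, \emph{Hom complexes and homotopy theory in the category of graphs}, European J. Combin. \textbf{30} (2009).

\bibitem[FSZ]{FSZ} J. Frisch, B. Seward and A. Zucker, \emph{Minimal subdynamics and minimal flows without characteristic measures}, Forum Math. Sigma \textbf{12} (2024).

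\bibitem[GGKNV]{GGKNV} E. Gardella, S. Geffen, J. Kranz, P. Naryshkin and A. Vaccaro, \emph{Tracially amenable actions and purely infinite crossed products}, Math. Ann. \textbf{390} (2024).

\bibitem[Ka]{Ka} T. Katsura, \emph{A class of $C^*$-algebras generalizing both graph algebras and homeomorphism $C^*$-algebras I, fundamental results}, Trans. Amer. Math. Soc. \textbf{356} (2004).

\bibitem[Ki]{Ki} A. Kishimoto, \emph{Outer automorphisms and reduced crossed products of simple $C^*$-algebras}, Comm. Math. Phys. \textbf{81} (1981).

\bibitem[La]{La} A. J. Lazar, \emph{Spaces of affine continuous functions on simplexes}, Trans. Amer. Math. Soc. \textbf{134} (1968).

\bibitem[LMNSS]{LMNSS} J. Luke\v s, J. Mal\'y, I. Netuka, M. Smr\v cka and J. Spurn\'y, \emph{On approximation of affine Baire-one functions}, Israel J. Math. \textbf{134} (2003).

\bibitem[Oz]{Oz} N. Ozawa, \emph{Amenable actions and exactness for discrete groups}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{330} (2000).

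\bibitem[OS]{OS} N. Ozawa and Y. Suzuki, \emph{On characterizations of amenable $C^*$-dynamical systems and new examples}, Selecta Math. (N.S.) \textbf{27} (2021).

\bibitem[STW]{STW} C. Schafhauser, A. Tikuisis and S. White, \emph{Nuclear $C^*$-algebras: 99 problems}, arXiv:2506.10902.

\bibitem[St]{St} R. A. Struble, \emph{Metrics in locally compact groups}, Compositio Math. \textbf{28} (1974).

\bibitem[Su0]{Su0} Y. Suzuki, \emph{Simple equivariant $C^*$-algebras whose full and reduced crossed products coincide}, J. Noncommut. Geom. \textbf{13} (2019).

\bibitem[Su1]{Su1} Y. Suzuki, \emph{Every countable group admits amenable actions on stably finite simple $C^*$-algebras}, Amer. J. Math.

\bibitem[Su2]{Su2} Y. Suzuki, \emph{Amenable actions on finite simple $C^*$-algebras arising from flows on Pimsner algebras}, M\"unster J. Math., to appear.

\bibitem[Su3]{Su3} Y. Suzuki, \emph{Free groups amenably act on unital simple AF-algebras}, arXiv:2610.01460.

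\bibitem[Th]{Th} K. Thomsen, \emph{Inductive limits of interval algebras: the tracial state space}, Amer. J. Math. \textbf{116} (1994).

\end{thebibliography}

\end{document}
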